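\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\ep{\epsilon}
\def\L{\Lambda}
\def\n{\nabla}
\def\P{\mathcal P}
\def\X{\mathcal X}
\def\N{\mathcal N}
\def\G{\mathcal G}
\def\KL{\mathrm{KL}}
\def\Ent{\mathrm{Ent}}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}

\begin{document}

\title{Intrinsic hypercontractivity of $P(\phi)_2$ Hamiltonians\\ in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hamiltonian of the $P(\phi)_2$ quantum field on a circle becomes a Dirichlet form
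operator under the ground state transformation. We determine when this operator satisfies a
logarithmic Sobolev inequality with a constant independent of the length of the circle. For every
semibounded polynomial $P$, at any strength of coupling, this happens if and only if the
susceptibility is finite. For each $P$ the condition holds on an open set of external fields of
full Lebesgue measure. Nelson's hypercontractive inequality then holds for the interacting field in
infinite volume. The proof rests on an exchange inequality for triangular transport maps, which
yields estimates that are uniform in the boundary condition and in the ultraviolet cutoff.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $H$ be a Schr\"odinger operator with ground state energy $\lambda$ and positive ground state
$\psi$. Conjugating $H-\lambda$ by $\psi$ produces the generator $\hat H$ of a Markov semigroup,
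which is symmetric for the measure with density $\psi^2$. In the terminology of Davies and Simon
\cite{DS84}, $H$ is \emph{intrinsically hypercontractive} if this semigroup is hypercontractive.
By \cite{G75} this amounts to a logarithmic Sobolev inequality for $\hat H$. The model case is the
free Bose field. Nelson \cite{Ne73} proved that it is hypercontractive with constants that depend
only on the mass, and not on the number of degrees of freedom or on the volume.

Gross \cite{G24} has shown that intrinsic hypercontractivity survives the addition of a potential
$V$ for which $M=\|e^V\|_\kappa\|e^{-V}\|_\nu$ is finite, with suitable $\kappa$ and $\nu$. The new
Sobolev constant is bounded by a power of $M$, in any dimension. His last example is a finite
dimensional model of the $\phi^4$ field. For the field itself two things stand in the way. The
interaction is a Wick polynomial, for which $\|e^V\|_\kappa=\infty$. It is also extensive, so that
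$M$ is exponentially large in the volume even after regularization. The second difficulty is not
merely technical. A logarithmic Sobolev inequality that is uniform in the volume implies a mass
gap, and some polynomials have a phase transition \cite{GJS75}.

We will show that an infinite susceptibility is the only obstruction. Let $P$ be a polynomial that
is bounded below, and let $H_\ell$ be the Hamiltonian with interaction density
$\wick{P(\phi)}-h\phi$ on a circle of length $\ell$. Let $\P(h)$ be the pressure, that is, minus
the vacuum energy per unit length in the limit $\ell\to\infty$. We will prove that the ground state
measures $m_\ell$ satisfy
\begin{equation}\label{I1}
\Ent_{m_\ell}(u^2)\le 2c\,(\hat H_\ell u,u),
\end{equation}
with $c$ independent of $\ell$ for large $\ell$, if and only if
\begin{equation}\label{I2}
\P(h+g)+\P(h-g)-2\P(h)=O(g^2)\qquad\text{as } g\to0 .
\end{equation}
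Nothing is assumed about the size or the signs of the lower coefficients of $P$. Since $\P$ is
convex, \eqref{I2} holds for almost every $h$. When it holds, the infinite volume field satisfies
Nelson's inequality with $1/c$ in the place of the mass.

\bigskip

The closest earlier results concern a different operator, the generator of the stochastic
quantization dynamics. Bauerschmidt and Dagallier \cite{BD24} proved that it satisfies a
logarithmic Sobolev inequality for $\phi^4_2$ and $\phi^4_3$ when the susceptibility at zero field
is bounded. The sinh-Gordon model was treated in \cite{ABBD}. These proofs use the inequality of
Ding, Song and Sun \cite{DSS23}, which is available for a special class of even potentials. For a
general polynomial we know of no earlier volume independent Sobolev constant for the Hamiltonian,
even at weak coupling.

A mass gap, which is a consequence of \eqref{I1}, is classical at weak coupling \cite{GJS74}, in a
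strong external field \cite{Sp74}, at low temperature \cite{Im81}, and for the quartic interaction
with $h\ne0$ \cite{GRS75b}. Fr\"ohlich and Simon \cite{FS77} constructed pure states for general
$P$ and related their uniqueness to the differentiability of the pressure, as Lebowitz and
Martin-L\"of \cite{LM72} had done for the Ising model.

For bounded spins on a lattice, the relation between logarithmic Sobolev inequalities and mixing
was established by Stroock and Zegarlinski \cite{SZ92}, Lu and Yau \cite{LY93}, and Martinelli and
Olivieri \cite{MO94}. The last paper also contains a finite size criterion for monotone systems.
Martinelli, Olivieri and Schonmann \cite{MOS94} discovered that in two dimensions a boundary, being
one dimensional, cannot carry correlations by itself. See \cite{Ott25} for a recent account. These
works are the model for Sections \ref{secdecay} to \ref{sechyp}. Their estimates depend on a bounded
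interaction and do not survive the continuum limit.

\bigskip

Several other borrowed ideas enter the proof. The splitting of a Wick polynomial in Section
\ref{secsemi} is Nelson's (see \cite[Chapter V]{Si74}). The Jacobian inequality in Section
\ref{secex} is the one in Knothe's proof of the Brunn--Minkowski inequality \cite{Kn57}, used here
with a weight that varies from site to site. The resulting estimates are a static counterpart of
coming down from infinity for stochastic PDE \cite{MW17}. Bounding an integral of the boundary
influence over the external field by a surface term is familiar from the random field Ising model
\cite{AP19}. Lemma \ref{lemtwo} is due in essence to Cesi \cite{Ce01} and to Dai Pra, Paganoni and
Posta \cite{DPP02}. The passage from entropy to hypercontractivity is the duality of \cite{CC09}.

\section{Statements}

\subsection{The main theorem}

\begin{notation}[The Hamiltonian and its ground state representation]\label{notH}
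Fix a real polynomial $P$ of degree $2n\ge4$ with positive leading coefficient. The length $\ell$
will always be an even integer. Let $\gamma_\ell$ be the centered Gaussian measure on distributions
over $\R/\ell\Z$ with covariance $\frac12(1-\partial_x^2)^{-1/2}$, and let $\n$ be the $L^2(dx)$
gradient. The Hamiltonian is the self-adjoint operator in $L^2(\gamma_\ell)$ given by
\[
H_\ell(h)=\tfrac12\n^*\n+\int_0^\ell\big(\wick{P(\phi(x))}-h\phi(x)\big)\,dx .
\]
Wick ordering refers to the free field of unit mass in infinite volume.

The following facts are standard \cite{Si74,HK74,GRS76,AH77}. The operators $e^{-tH_\ell}$ are of
trace class. The lowest eigenvalue $\lambda_\ell(h)$ is simple and has a normalized eigenfunction
$\psi_\ell>0$. Put
\[
m_\ell=\psi_\ell^2\gamma_\ell,\qquad \hat H_\ell=\psi_\ell^{-1}(H_\ell-\lambda_\ell)\psi_\ell .
\]
Then $e^{-t\hat H_\ell}$ is a symmetric Markov semigroup in $L^2(m_\ell)$, and
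\begin{equation}\label{form}
(\hat H_\ell u,u)=\tfrac12\int|\n u|^2\,dm_\ell
\end{equation}
for smooth cylinder functions $u$ with bounded derivatives. The pressure
$\P(h)=-\lim_{\ell\to\infty}\lambda_\ell(h)/\ell$ exists, is finite and convex, and agrees with the
pressure for free or Dirichlet boundary conditions.

We write $\nu_\ell$ for the law of the stationary Markov process with generator $-\hat H_\ell$. It
is a measure on fields $\phi(x_1,x_2)$ over the cylinder, with $x_2$ as the time. For
$\zeta\in C_c^\infty(\R^2)$ with $0\le\zeta\le1$, we write $\nu_\zeta$ for the Euclidean free field
on $\R^2$ weighted by $\exp(-\int\zeta(\wick{P(\phi)}-h\phi))$ and normalized. Finally,
$\Ent_m(f)=m(f\log f)-m(f)\log m(f)$.
\end{notation}

\begin{theorem}[Main theorem]\label{thmM}
For each real $h$ the following two conditions are equivalent.
\begin{itemize}
\item[1.] $\displaystyle\limsup_{g\to0}\,g^{-2}\big(\P(h+g)+\P(h-g)-2\P(h)\big)<\infty$.
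\item[2.] There are $c$ and $\ell_0$ such that \eqref{I1} holds for all $\ell\ge\ell_0$ and all $u$
in the form domain of $\hat H_\ell$.
\end{itemize}
Let $\mathcal R$ be the set of $h$ for which they hold.
\begin{itemize}
\item[a.] $\mathcal R$ is open and its complement has Lebesgue measure zero. The constants $c$ and
$\ell_0$ can be chosen uniformly on compact subsets of $\mathcal R$.
\end{itemize}
Suppose now that $h\in\mathcal R$.
\begin{itemize}
\item[b.] The measures $\nu_\ell$ converge, in total variation on every bounded region, to a
Euclidean invariant and reflection positive measure $\nu$. The measures $\nu_\zeta$ have the same
limit as the set $\{\zeta=1\}$ exhausts the plane.
\item[c.] Let $F$ depend on the field in $\{x_2\le0\}$ and $G$ on the field in $\{x_2\ge t\}$. If
$p,q>1$ and $(p-1)(q-1)\ge e^{-2t/c}$ then
\[
|\nu(FG)|\le\|F\|_{L^p(\nu)}\|G\|_{L^q(\nu)} .
\]
\item[d.] The law $m_\infty$ of the time zero field under $\nu$ satisfies
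\[
\Ent_{m_\infty}(u^2)\le c\int|\n u|^2\,dm_\infty
\]
for all bounded smooth cylinder functions $u$ with bounded derivatives.
\item[e.] The Osterwalder--Schrader Hamiltonian of $\nu$ has a unique vacuum and a spectral gap of
at least $1/c$.
\end{itemize}
\end{theorem}

\begin{remark}[Overview]
The implication from 2 to 1 is a short consequence of Federbush's semi-boundedness theorem. The work
lies in the converse, and it is done on a lattice. Wick ordering makes the lattice action less and
less convex as the spacing tends to zero. We show in Section \ref{secsemi} that it is nevertheless
semi-convex at a typical field, in every direction, with a constant whose tail is doubly
exponentially small. Section \ref{secex} converts this into bounds on entropies and partition
functions for arbitrary boundary conditions. Section \ref{secdecay} shows that Condition 1 forces
the influence of the boundary to decay. Section \ref{secpin} shows that mixing persists when the
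field is prescribed arbitrarily on part of a line. In Section \ref{sechyp} we reveal two time
slices piece by piece and obtain hypercontractivity. The next three subsections state these steps.
\end{remark}

\subsection{Uniformity in the boundary condition}

\begin{notation}[The lattice model]\label{notlat}
Let $\ep=2^{-J}$. Sites are points of $\ep\Z^2$, and $xy$ denotes a pair of nearest neighbors. We
write $\int f=\ep^2\sum_xf_x$, $\phi(f)=\int f\phi$ and $\phi(Q)=\int_Q\phi$. With $|x|$ the maximum
norm, put
\[
\L_r=\{|x|<r\},\qquad \bar\L_r=\{|x|\le r\},\qquad Q_0=[0,1)^2 .
\]
The radii $r,R$ of boxes are positive integers. Let $\gamma$ be the centered Gaussian measure on
the infinite lattice with covariance $\G=(1-\Delta_\ep)^{-1}$. Put
$\wick{P}_v=\exp(-\frac v2\frac{d^2}{dt^2})P$ and
\[
U(t)=\tfrac12t^2+\wick{P}_{\G(0)}(t),\qquad
S(\phi)=\tfrac12\sum_{xy}(\phi_x-\phi_y)^2+\int U(\phi).
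\]
The sums extend over a finite box that contains all sites under discussion. Spins are confined to
$[-1/\ep,1/\ep]$. Given a finite set $\L$, a boundary condition $\xi$ and a field $h$, which may
depend on the site, $\mu^\xi_{\L,h}$ is the probability measure with density proportional to
$e^{-S(\phi)+\phi(h)}$ and with $\phi=\xi$ off $\L$. The boundary conditions $\pm1/\ep$ are denoted
by $\pm$. We abbreviate $\mu^\xi_{\L_r,h}$ to $\mu^\xi_{r,h}$, and often omit $h$. A measure is
\emph{Gibbs in $\L$} if its conditional law given the spins off $\L$ is $\mu^\xi_\L$. The same
density defines a measure on a lattice torus.

Throughout, $h$ lies in a fixed compact interval $I$ and $\ep$ is small. Unless we say otherwise,
$C$ denotes a constant that depends only on $P$ and $I$.
\end{notation}

We use three known facts about this model \cite{GRS75,GRS76,HK74,Pr74}, \cite[Chapter VIII]{Si74}.
\begin{itemize}
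\item[(L1)] (FKG.) The measure $\mu^\xi_{\L,h}$ is stochastically increasing in $\xi$ and in $h$.
Hence every measure that is Gibbs in $\L$ lies between $\mu^-_\L$ and $\mu^+_\L$.
\item[(L2)] (Nelson's estimate.) Let $V=\int\zeta(\wick{P}_{\G(0)}(\phi)-h\phi)$. Then $e^{-V}$ is
bounded in each $L^p(\gamma)$, $p<\infty$, uniformly in $\ep$ and $h\in I$. Let $\mu_\zeta$ be the
normalized measure $e^{-V}\gamma$, with the spins confined on the support of $\zeta$. It is Gibbs
in $\L_r$ if $\zeta=1$ on $\bar\L_r$, and $\mu_\zeta(F)\le C_\zeta\|F\|_{L^2(\gamma)}$.
\item[(L3)] (Lattice approximation.) As $\ep\to0$, $\mu_\zeta$ converges to $\nu_\zeta$. The measure
on the torus with sides $\ell$ and $\ell'$ converges to $\nu_\ell$ as first $\ep\to0$ and then
$\ell'\to\infty$. This is convergence of the joint laws of finitely many fields, smeared in
space-time or along rows at integer times.
\end{itemize}
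The confinement of the spins does not affect (L2) or (L3). In a bounded region it fails with
Gaussian probability tending to zero, because $\G(0)\le CJ$.

\begin{theorem}[Uniform local bound]\label{thmloc}
If $F\ge0$ depends only on the spins in $\bar\L_1$ then
$\mu_6^\xi(F)\le C\|F\|_{L^2(\gamma)}$ for every boundary condition $\xi$.
\end{theorem}

\subsection{Decay of the boundary influence}

Put
\[
M^\pm_r(h)=\mu^\pm_{r,h}(\phi(Q_0)),\qquad \delta_r(h)=M_r^+(h)-M_r^-(h).
\]
By (L1), $M_r^\pm$ increases with $h$. As $r$ grows, $M_r^+$ decreases and $M_r^-$ increases.

\begin{theorem}\label{thmdecay}
Suppose that Condition 1 holds at $h_0$. Then there is a constant $C_*$ such that, for all $h$ in a
neighborhood of $h_0$,
\begin{equation}\label{decay}
\limsup_{\ep\to0}\delta_r(h)\le C_*r^{-4}\qquad\text{for all } r\ge6 .
\end{equation}
\end{theorem}

\begin{theorem}[Mixing in the presence of a pinned line]\label{thmpin}
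Assume \eqref{decay}. There is a constant $C$, depending also on $C_*$, for which the following
holds for each $R\ge12$ once $\ep$ is small enough. Let $\Sigma$ be any set of sites of $\L_R$ on
the axis $\{x_2=0\}$, and let $\xi,\xi'$ be boundary conditions that agree on $\Sigma$. Put
$\eta(R)=C\exp(-\sqrt R/C)$. Then $\mu^\xi_{\L_R\setminus\Sigma}$ and
$\mu^{\xi'}_{\L_R\setminus\Sigma}$ have these properties.
\begin{itemize}
\item[a.] Their restrictions to $\bar\L_s$, $s\le R/2$, differ by at most $\eta(R)$ in total
variation.
\item[b.] The densities of their restrictions to $\bar\L_1\setminus\Sigma$ have ratio at most
$1+\eta(R)$.
\end{itemize}
\end{theorem}

\subsection{A criterion for hypercontractivity}

\begin{theorem}\label{thmcrit}
Let $X=(X_1,\dots,X_L)$ and $Y=(Y_1,\dots,Y_L)$ be sequences of random vectors whose joint law
$\mu$ has a positive continuous density on a cube. Suppose that for all $i,j$, and all values of
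$X_1,\dots,X_{i-1}$ and $Y_1,\dots,Y_{j-1}$, the conditional law of $(X_i,Y_j)$ has a density $w$
with respect to the product of its two marginals which satisfies $|w-1|\le\eta_{|i-j|}$. Then
\[
|\mu(F(X)G(Y))|\le\|F\|_p\|G\|_p\qquad\text{for}\quad p=1+4\sum_{k\ge0}(k+1)\eta_k .
\]
\end{theorem}

\section{Semi-convexity of the action at a typical field}\label{secsemi}

\subsection{The regularity index}

\begin{notation}
A \emph{dyadic square of level} $j$, $0\le j\le J$, is a set $q=z+[0,2^{-j})^2$ with
$z\in2^{-j}\Z^2$. We call $z$ its corner. Let $\Pi_k$ be the operator that averages over the
squares of level $k$. For $1\le k\le J$ let $v_k$ be the variance of $(\Pi_k\phi)_0$ under $\gamma$.
Then $v_k\le Ck$ and $v_J=\G(0)$. Put $U_k(t)=\frac12t^2+\wick{P}_{v_k}(t)$. Young's inequality,
applied to the lower order terms, gives
\begin{equation}\label{Uk}
U_k''(t)\ge C^{-1}t^{2n-2}-Ck^{n-1}.
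\end{equation}
For $2\le d\le2n$ define
\[
Y_{k,d}=U^{(d)}(\phi)-U_k^{(d)}(\Pi_k\phi).
\]
This vanishes if $d=2n$ or $k=J$. Let $\alpha=1/(14n)$. For a square $q$ of level $j$ put
\[
\|Y\|_q=\max_{j\le i\le J}2^{-\alpha(i-j)}\max_{x\in q}|(\Pi_iY)_x| .
\]
The \emph{regularity index} $k_q(\phi)$ is the least $k\ge\max(j,1)$ such that
$\|Y_{k,d}\|_q\le\kappa_0$ for all $d$. The constant $\kappa_0>0$ depends only on $P$ and is chosen
in the proof of Theorem \ref{thmsemi}. The index depends only on the spins in $q$, and $k_q\le J$.
\end{notation}

\begin{lemma}\label{lemtail}
There is $b\in(0,1)$ such that, for every square $q$ of level $j$,
\[
\gamma(k_q>k)\le C\exp(-2^{bk}/C)\qquad\text{if } k\ge\max(1,j/b).
\]
\end{lemma}

\begin{proof}
We may assume that $k<J$. The Hausdorff--Young inequality and Plancherel's theorem give
$\|\G\|_s\le C_s$ for $s<\infty$ and $\|\G(\cdot+z)-\G\|_2\le C|z|^{1/2}$, uniformly in $\ep$.
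Regard $\G(x-y)$ as a function on $Q\times Q$, where $Q$ is the unit square containing $q$.
Applying $\Pi_k$ in either variable contracts every $L^s$ norm, and changes $\G$ by at most
$C2^{-k/2}$ in $L^2$.

Each $Y_{k,d}$ is a fixed linear combination of the fields
$\wick{\phi^e}-\wick{(\Pi_k\phi)^e}$, $1\le e\le2n$, each term being Wick ordered by its own
variance. The covariance of such a field is
\[
e!\,\big(\G^e-(\Pi^x_k\G)^e-(\Pi_k^y\G)^e+(\Pi_k^x\Pi_k^y\G)^e\big).
\]
By H\"older's inequality and interpolation, its norm in $L^{4/\alpha}(Q\times Q)$ is at most
$C2^{-2\beta k}$ for some $\beta\in(0,1)$. If $q'\subset Q$ has level $i$, its mean over
$q'\times q'$ is at most $2^{\alpha i}$ times this norm. So $(\Pi_iY_{k,d})_x$ has $L^2(\gamma)$
norm at most $C2^{\alpha i/2-\beta k}$. It is a polynomial of degree at most $2n$, so its
$L^p(\gamma)$ norm is larger by at most a factor $p^n$. There are $4^{i-j}$ squares of level $i$ in
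$q$. Hence, for $p\ge8/\alpha$,
\[
\big\|\,\|Y_{k,d}\|_q\big\|_{L^p(\gamma)}
\le Cp^n\sum_{i\ge j}2^{-\alpha(i-j)}4^{(i-j)/p}2^{\alpha i/2-\beta k}
\le Cp^n2^{\alpha j/2-\beta k}.
\]
Take $b=\beta/(2n)$. For $j\le bk$ the right side is at most $Cp^n2^{-nbk}$. Chebyshev's inequality
with $p$ a small multiple of $2^{bk}$ gives the claim. If this $p$ is less than $8/\alpha$, the claim
holds after an increase of $C$.
\end{proof}

\subsection{The excess action}

\begin{notation}\label{notcut}
Let $\vartheta(t)=70\pi\int_0^t(s(1-s))_+^3\,ds$. This function equals $0$ for $t\le0$ and $\pi/2$
for $t\ge1$. The \emph{cutoff of level} $j$, with center $z\in2^{-j}\Z^2$ and radius
$s\in2^{-j}\mathbb N$, is given by
\[
\theta_x=\vartheta\big(2^j(s-|x-z|)\big),\qquad \chi=\sin^2\theta,\qquad
\rho=\sin\theta\cos\theta=\sqrt{\chi(1-\chi)} .
\]
Its \emph{collar} is $A=\{s-2^{-j}\le|x-z|\le s\}$, with area $|A|$. Inside the collar $\chi=1$,
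and outside it $\chi=0$. The \emph{squares of the collar} are the squares of level $j$ whose
closures lie in $A$. They cover $\{\rho>0\}$. For two configurations $\phi,\phi'$ put
$D=\phi'-\phi$ and
\[
\X(\phi,\phi')=S(\phi+\chi D)+S(\phi'-\chi D)-S(\phi)-S(\phi').
\]
This is the cost in action of exchanging the two configurations inside the collar.
\end{notation}

\begin{theorem}\label{thmsemi}
Let $\mathcal W$ be any partition of the squares of the collar into dyadic squares. For all
$\phi,\phi'$ with spins in $[-1/\ep,1/\ep]$,
\begin{equation}\label{semi}
\X(\phi,\phi')+\int\rho^{3/2}D^2\le
C2^{4j}\sum_{q\in\mathcal W}k_q(\phi)^n\int_q\min(|D|,1)+C\ep^42^{8j}|A| .
\end{equation}
\end{theorem}

Only the regularity of $\phi$ enters the right side, and $\phi'$ is arbitrary. We first prove an
interpolation estimate. Put $u=\rho D$ and
\[
\N_q=\sum_{xy\subset q}(u_x-u_y)^2+\int_q\big(\rho^2D^{2n}+\rho^{3/2}D^2\big).
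\]

\begin{lemma}\label{leminterp}
Let $2\le d\le2n-1$, let $\pi$ be a polynomial, and put $w=\pi(\chi)\rho^2D^d$. There is a constant
$C$, depending only on $n$ and $\pi$, such that $|\int_qYw|\le C\|Y\|_q\,\N_q$ for every function
$Y$ and every square $q$ of level $j'\ge j$.
\end{lemma}

\begin{proof}
Let $N\ge1$. Let $T$ be the function $u/\max(\rho,N^{-4n})$ truncated to $[-N,N]$, and put
$\tilde w=\pi(\chi)u^2T^{d-2}$. Then $|\tilde w|\le|w|$, and $\tilde w=w$ unless $|D|>N$ or
$\rho<N^{-4n}$. If $|D|>N$ then $\rho^2|D|^d\le N^{-1}\rho^2D^{2n}$. If $|D|\le N$ and
$\rho<N^{-4n}$ then $\rho^2|D|^d\le N^{-1}\rho^{3/2}D^2$. So
\[
\|w-\tilde w\|_{L^1(q)}\le CN^{-1}\N_q .
\]
As a function of $(u,\rho,\chi)$, $\tilde w$ is locally Lipschitz. Its derivative in $u$ is at most
$CN^{6n}|u|$, and its derivatives in $\rho$ and $\chi$ are at most $CN^{6n}u^2$. Since $\rho$ and
$\chi$ have Lipschitz constants at most $C2^{j'}$,
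\[
|\tilde w_x-\tilde w_y|\le CN^{6n}\big((|u_x|+|u_y|)|u_x-u_y|+2^{j'}\ep(u_x^2+u_y^2)\big).
\]
Therefore $\ep\sum_{xy\subset q}|\tilde w_x-\tilde w_y|\le CN^{6n}2^{j'}\N_q$. The discrete $L^1$
Poincar\'e inequality on the squares of level $i\ge j'$ now gives
\[
\|w-\Pi_iw\|_{L^1(q)}\le C\big(N^{-1}+2^{j'-i}N^{6n}\big)\N_q\le C2^{-2\alpha(i-j')}\N_q ,
\]
where we have chosen $N=2^{2\alpha(i-j')}$. Also $\|w\|_{L^1(q)}\le C\N_q$. Insert these two bounds
into the identity
\[
\int_qYw=\int_q(\Pi_{j'}Y)(\Pi_{j'}w)+\sum_{i=j'+1}^J\int_q(\Pi_iY)(\Pi_iw-\Pi_{i-1}w).
\]
The term with index $i$ is at most $C2^{-\alpha(i-j')}\|Y\|_q\N_q$, and these terms are summable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmsemi}]
Consider first the gradient part of $S$. Since
\[
\chi_x(1-\chi_y)+\chi_y(1-\chi_x)=2\rho_x\rho_y+\sin^2(\theta_x-\theta_y),
\]
the pair $xy$ contributes to $\X$ the amount
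\[
-(\chi_xD_x-\chi_yD_y)\big((1-\chi_x)D_x-(1-\chi_y)D_y\big)
=-(u_x-u_y)^2+\sin^2(\theta_x-\theta_y)D_xD_y .
\]
On $[0,1]$ the function $\sin\vartheta\cos\vartheta$ is comparable to $t^4(1-t)^4$. Hence
$|\theta_x-\theta_y|\le C2^j\ep(\rho_x^{1/4}+2^j\ep)^3$, and the same holds with $\rho_y$. There are
at most $C|A|\ep^{-2}$ pairs with $\theta_x\ne\theta_y$, and $D^2\le4\ep^{-2}$. So the gradient part
of $\X$ is at most
\begin{equation}\label{grad}
-\sum_{xy}(u_x-u_y)^2+C2^{2j}\int\rho^{3/2}D^2+C\ep^42^{8j}|A| .
\end{equation}

Next consider the potential. For a polynomial $f$ and a real number $t$,
\begin{align}
f(t+\chi D)&+f(t+(1-\chi)D)-f(t)-f(t+D)\notag\\
&=-\sum_{d\ge2}f^{(d)}(t)\,\pi_d(\chi)\rho^2D^d\label{pot1}\\
&=-\rho^2D^2\int_0^1\!\!\int_0^1f''\big(t+(\sigma\chi+\tau(1-\chi))D\big)\,d\sigma\,d\tau,
\label{pot2}
\end{align}
where $\pi_d(\chi)=(1-\chi^d-(1-\chi)^d)/(d!\,\chi(1-\chi))$ is a polynomial. Fix $q\in\mathcal W$
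and let $k=k_q$. Use \eqref{pot1} with $f=U$ and $t=\phi_x$, and substitute
$U^{(d)}(\phi)=U_k^{(d)}(\Pi_k\phi)+Y_{k,d}$. By Lemma \ref{leminterp} the terms containing
$Y_{k,d}$ contribute at most $C\kappa_0\N_q$. The remaining terms add up to \eqref{pot2} with $f=U_k$
and $t=(\Pi_k\phi)_x$. One of $\chi$ and $1-\chi$ is at least $1/2$, so
\[
\int_0^1\!\!\int_0^1\big(t+(\sigma\chi+\tau(1-\chi))D\big)^{2n-2}d\sigma\,d\tau\ge C^{-1}D^{2n-2}
\]
for all $t$. By \eqref{Uk}, the potential part of $\X$ on $q$ is therefore at most
\begin{equation}\label{pot3}
-2c_1\int_q\rho^2D^{2n}+Ck^{n-1}\int_q\rho^2D^2+C\kappa_0\N_q
\end{equation}
for some $c_1>0$. Choose $\kappa_0$ so that $C\kappa_0\le\min(1,c_1)$ in the last term.

Add \eqref{grad} and \eqref{pot3}. The left side of \eqref{semi} is at most
\[
\sum_{q\in\mathcal W}\int_q\big(K_q\rho^{3/2}D^2-c_1\rho^2D^{2n}\big)+C\ep^42^{8j}|A|,
\qquad K_q=C(2^{2j}+k_q^{n-1}).
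\]
Since $n\ge2$ and $\rho\le1$, the integrand is positive only where
$|D|\le CK_q^{1/(2n-2)}\rho^{-1/4}$. At such sites
\[
K_q\rho^{3/2}D^2\le CK_q^{n/(n-1)}\min(|D|,1)\le C2^{4j}k_q^n\min(|D|,1).\qedhere
\]
\end{proof}

\section{The exchange inequality}\label{secex}

\subsection{Triangular couplings}

Enumerate the sites of a finite set $\L$ and take independent uniform random variables, one for
each site. A measure with a smooth positive density on $[-1/\ep,1/\ep]^\L$ can be sampled site by
site, by applying the inverse of the conditional distribution function to the uniform variable of
that site. Using the same variables for all measures defines the \emph{triangular coupling}. By
(L1) and induction over the sites, the sample of $\mu^\xi_{\L,h}$ is an increasing function of
$\xi$ and $h$. In particular, for samples $\phi,\phi'$ with the same field and any two boundary
conditions,
\begin{equation}\label{infl}
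\E\int_{z+Q_0}|\phi'-\phi|\le\delta_r\qquad\text{if } z\in\Z^2\text{ and } z+\L_r\subset\L .
\end{equation}
We write $\KL(\omega|\mu)=\omega(\log d\omega/d\mu)$ for relative entropy.

\begin{lemma}[Exchange inequality]\label{lemex}
Let $S_0,S_0',S_1,S_2$ be smooth functions on the cube, and let $Z_0,Z_0',Z_1,Z_2$ be the integrals
of $e^{-S_0},e^{-S_0'},e^{-S_1},e^{-S_2}$. Let $(\phi,\phi')$ be the triangular coupling of
$e^{-S_0}/Z_0$ and $e^{-S_0'}/Z_0'$. Given $\chi:\L\to[0,1]$, put
$\phi_1=\phi+\chi(\phi'-\phi)$ and $\phi_2=\phi'-\chi(\phi'-\phi)$. Then
\[
\KL\big(\mathrm{law}(\phi_1)\,\big|\,e^{-S_1}/Z_1\big)+\log\frac{Z_0Z_0'}{Z_1Z_2}
\le\E\big(S_1(\phi_1)+S_2(\phi_2)-S_0(\phi)-S_0'(\phi')\big).
\]
\end{lemma}

\begin{proof}
The map $\phi\mapsto\phi'$ is a diffeomorphism of the cube. Its Jacobian matrix is triangular, with
positive diagonal entries $t_x$. The same is true of $\phi\mapsto\phi_1$ and $\phi\mapsto\phi_2$,
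whose diagonal entries are $1-\chi_x+\chi_xt_x$ and $\chi_x+(1-\chi_x)t_x$. The product of these two
numbers is $t_x+\chi_x(1-\chi_x)(t_x-1)^2\ge t_x$. Write $\mathsf h$ for the differential entropy
$-\int f\log f$. The change of variables formula gives
\[
\mathsf h(\phi_1)+\mathsf h(\phi_2)\ge\mathsf h(\phi)+\mathsf h(\phi').
\]
Now $\mathsf h(\phi)=\E S_0(\phi)+\log Z_0$, and similarly for $\phi'$. For $i=1,2$,
\[
\mathsf h(\phi_i)=\E S_i(\phi_i)+\log Z_i-\KL(\mathrm{law}(\phi_i)\,|\,e^{-S_i}/Z_i).
\]
Substitute these identities and discard the nonnegative relative entropy with $i=2$.
\end{proof}

Two special cases will be used. In both, $\chi$ is a cutoff as in Notation \ref{notcut}. The terms
containing $h$ cancel because $\phi_1+\phi_2=\phi+\phi'$.

First suppose that $\chi=0$ off $\L$. Let $S_0=S_1$ be the action with boundary condition $\xi$, and
$S_0'=S_2$ the action with boundary condition $\xi'$. Since $\phi_1=\phi'$ where $\chi=1$, and
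restriction decreases relative entropy,
\begin{equation}\label{KL}
\KL\big(\mu^{\xi'}_\L|_{\{\chi=1\}}\ \big|\ \mu^\xi_\L|_{\{\chi=1\}}\big)\le\E\,\X(\phi,\phi').
\end{equation}

Second, let $r<R$ and fix the spins on a set $\Sigma\subset\L_R$. Let $Z(a,\xi)$ be the integral of
$e^{-S(\phi)+\phi(h)}$ over the spins in $\L_R\setminus(\bar\L_r\cup\Sigma)$, when $\phi=a$ on
$\bar\L_r\setminus\Sigma$ and $\phi=\xi$ off $\L_R$. Suppose that $\chi=1$ on $\bar\L_r$ and $\chi=0$
off $\L_R$. Let $\phi$ and $\phi'$ have the data $(a,\xi)$ and $(a',\xi')$. Then $\phi_1$ and
$\phi_2$ have the data $(a',\xi)$ and $(a,\xi')$, and the spins on $\Sigma$ are unchanged. So
\begin{equation}\label{cross}
\log\frac{Z(a,\xi)Z(a',\xi')}{Z(a',\xi)Z(a,\xi')}\le\E\,\X(\phi,\phi').
\end{equation}
Let $\Gamma(r,R)$ be the supremum of the left side over $a,a',\xi,\xi'$, over all sets $\Sigma$
contained in the axis $\{x_2=0\}$, and over the spins on $\Sigma$. Under the boundary condition
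$\xi$, the field on $\bar\L_r\setminus\Sigma$ has density proportional to $Z(\cdot,\xi)$. Hence
\begin{equation}\label{ratio}
\text{two such densities, with the same spins on $\Sigma$, have ratio at most } e^{\Gamma(r,R)} .
\end{equation}

\subsection{Regularity near an arbitrary boundary}

For a square $q$ of level $j$ with corner $z$, let $q^*=\{|x-z|<2\cdot2^{-j}\}$.

\begin{lemma}\label{lemmom}
If $q$ has level $j$ and $\mu$ is Gibbs in $q^*$ then $\mu(k_q^{2n})\le C(1+j)^{2n}$.
\end{lemma}

\begin{proof}
If $j>J/2$ this follows from $k_q\le J$. Let $j\le J/2$. It suffices to treat
$\mu=\mu^{\xi'}_{q^*}$ with $q\subset Q_0$. Fix $\zeta$ equal to $1$ on $\bar\L_6$. By (L2), the
bound of Lemma \ref{lemtail} holds for $\mu_\zeta$ in place of $\gamma$.

Use the cutoff of level $j$ with center $z$ and radius $2\cdot2^{-j}$. Then $\chi=1$ on $q$ and
$\chi=0$ off $q^*$. Apply \eqref{KL} and \eqref{semi}, with $\mathcal W$ the twelve squares of the
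collar, and average over $\xi$ distributed according to $\mu_\zeta$. The configuration $\phi$ then
has law $\mu_\zeta$. Since relative entropy is convex and $\ep^42^{8j}\le1$,
\[
\KL(\mu|_q\ |\ \mu_\zeta|_q)\le C2^{4j}\sum_{q'\in\mathcal W}4^{-j}\mu_\zeta(k_{q'}^n)+C
\le C2^{3j}.
\]
For any event $B$ depending on the spins in $q$,
\[
\mu(B)\log(1/\mu_\zeta(B))\le\KL(\mu|_q\ |\ \mu_\zeta|_q)+\log2 .
\]
Hence $\mu(k_q>k)\le C2^{3j-bk}$ for $k\ge\max(1,j/b)$, and the moment bound follows.
\end{proof}

\begin{lemma}\label{lemann}
Let $r\ge1$ and $w\ge2$ be integers, let $R=r+2w+1$, and put $\hat\delta_y=\min(\delta_y,1)$. Then
\[
\Gamma(r,R)\le C\Big(1+\sum_{y=2}^w\hat\delta_y^{1/2}+R\,\hat\delta_w^{1/2}+\ep^4R\Big).
\]
\end{lemma}

\begin{proof}
Apply \eqref{cross} and \eqref{semi} with the cutoff of level $0$, center $0$ and radius $r+w+1$.
The law of $\phi$ is Gibbs in $\L=\L_R\setminus(\bar\L_r\cup\Sigma)$. Let $Q$ be a square of the
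collar, with corner $z=(z_1,z_2)$.

If $|z_2|\ge2$, put $Q$ itself into $\mathcal W$. With $y=\min(w,|z_2|)\ge2$ we have
$z+\L_y\subset\L$. Lemma \ref{lemmom}, \eqref{infl} and the Schwarz inequality give
\[
\E\Big(k_Q^n\int_Q\min(|D|,1)\Big)\le C\hat\delta_y^{1/2}.
\]
Each value $y<w$ occurs for four squares, and the value $w$ for at most $8R$ squares.

There remain six squares, those with $|z_2|\le1$. Partition each of them into the maximal dyadic
squares $q$ such that either $q^*$ misses the axis or $q$ has level $J$. A piece of level $j$ lies
within distance $C2^{-j}$ of the axis, so the pieces of level $j$ have total area at most
$C2^{-j}$. For each of them $\E k_q^n\le C(1+j)^n$. This follows from Lemma \ref{lemmom} if $j<J$,
since then $q^*\subset\L$, and from $k_q\le J$ if $j=J$. So the six squares contribute at most
$C\sum_j2^{-j}(1+j)^n\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmloc}]
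Lemma \ref{lemann} with $r=1$ and $w=2$ gives
\begin{equation}\label{harnack}
\Gamma(1,6)\le C .
\end{equation}
By \eqref{ratio}, $\mu_6^\xi(F)\le C\mu_6^{\xi'}(F)$ for all $\xi,\xi'$. Average over $\xi'$ with
respect to $\mu_\zeta$, where $\zeta=1$ on $\bar\L_6$, and use (L2).
\end{proof}

\section{From the susceptibility to the boundary influence}\label{secdecay}

Put $K_R=(\log R)^{1/4}$. Let $Q=z+Q_0$ be a unit square and let $\mu$ be Gibbs in $z+\L_6$. Theorem
\ref{thmloc} and Lemma \ref{lemtail} give $\mu(k_Q>k)\le C\exp(-2^{bk}/C)$. The quantity
$2^{bK_R^{1/n}}$ grows faster than any multiple of $\log R$. So there is $R_0$, depending only on
$P$ and $I$, such that $\mu(k_Q^n;\,k_Q^n>K_R)\le R^{-2}$ for $R\ge R_0$. If the law of $\phi$ is
such a measure, or is dominated by one, it follows that
\begin{equation}\label{KR}
\E\Big(k_Q^n\int_Q\min(|D|,1)\Big)\le K_R\,\E\int_Q|D|+R^{-2}\qquad(R\ge R_0).
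\end{equation}

\subsection{A first bound}

\begin{lemma}\label{lemfirst}
Suppose that Condition 1 holds at an interior point $h_0$ of $I$. Then for arbitrarily large $r$
there is a neighborhood of $h_0$ on which
\begin{equation}\label{start}
\limsup_{\ep\to0}\delta_r(h)\le\frac{\sqrt{\log r}}r .
\end{equation}
\end{lemma}

\begin{proof}
Let $h_1<h_2$ be points of $I$, put $g=h_2-h_1$, and let $R$ be large. Let $\chi$ be the cutoff of
level $0$, center $0$ and radius $R$. Apply Lemma \ref{lemex} in $\L_{2R}$ to the following four
actions.
\begin{center}
\begin{tabular}{c|cccc}
 & $S_0$ & $S_0'$ & $S_1$ & $S_2$\\ \hline
boundary condition & $-$ & $+$ & $-$ & $+$\\
field & $h_1$ & $h_2$ & $h_1+g\chi$ & $h_2-g\chi$
\end{tabular}
\end{center}
Then $D\ge0$. The terms containing the fields add up to $2g\int\rho^2D$, which is at most
$\int\rho^{3/2}D^2+Cg^2R$. For each square $Q$ of the collar, (L1) gives
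$\E\int_QD\le M_R^+(h_2)-M_R^-(h_1)$. So \eqref{semi} and \eqref{KR} yield
\begin{equation}\label{up}
\log\frac{Z_0'}{Z_2}-\log\frac{Z_1}{Z_0}
\le CR\Big(K_R\big(M_R^+(h_2)-M_R^-(h_1)\big)+R^{-2}+g^2+\ep^4\Big).
\end{equation}
On the other hand, by (L1),
\begin{align*}
\log\frac{Z_0'}{Z_2}&=\int_0^g\mu^+_{2R,h_2-t\chi}(\phi(\chi))\,dt
\ \ge\int_{h_1}^{h_2}\mu^+_{2R,h}(\phi(\chi))\,dh,\\
\log\frac{Z_1}{Z_0}&=\int_0^g\mu^-_{2R,h_1+t\chi}(\phi(\chi))\,dt
\ \le\int_{h_1}^{h_2}\mu^-_{2R,h}(\phi(\chi))\,dh .
\end{align*}
The difference $(\mu^+_{2R,h}-\mu^-_{2R,h})(\phi_x)$ is nonnegative at every site. We may therefore
keep only $R^2$ of the unit squares $z+Q_0$ on which $\chi=1$. For these,
$\L_{2R}\subset z+\L_{3R}$. Hence the left side of \eqref{up} is at least
$gR^2(M^+_{3R}(h_1)-M^-_{3R}(h_2))$, and
\begin{equation}\label{rec1}
M^+_{3R}(h_1)-M^-_{3R}(h_2)\le\frac C{gR}
\Big(K_R\big(M_R^+(h_2)-M_R^-(h_1)\big)+R^{-2}+g^2+\ep^4\Big).
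\end{equation}

We now bring in the pressure. Fix $r\ge6$. The mean of $\phi(Q_0)$ on a large torus lies between
$M_r^-(h)$ and $M_r^+(h)$. By (L3) it converges to $\nu_\ell(\phi(Q_0))=-\lambda_\ell'(h)/\ell$,
uniform integrability being supplied by Theorem \ref{thmloc}. The convex functions
$-\lambda_\ell/\ell$ converge to $\P$, so the limit points of their derivatives lie between the one
sided derivatives $\P'_-(h)$ and $\P'_+(h)$. Thus
\begin{equation}\label{press}
\limsup_{\ep\to0}M_r^-(h)\le\P_+'(h),\qquad\liminf_{\ep\to0}M_r^+(h)\ge\P_-'(h).
\end{equation}
By convexity and Condition 1 there is a constant $C_0$ such that, for small $g>0$,
\begin{equation}\label{lip}
\P'_+(h_0+2g)-\P'_-(h_0-2g)\le\frac{\P(h_0+4g)+\P(h_0-4g)-2\P(h_0)}{2g}\le C_0g .
\end{equation}

Define
\[
\Delta_R(g)=\limsup_{\ep\to0}\big(M_R^+(h_0+g)-M_R^-(h_0-g)\big).
\]
This is increasing in $g$, and finite by Theorem \ref{thmloc}. Write \eqref{rec1} for the two
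intervals $[h_0+g,h_0+2g]$ and $[h_0-2g,h_0-g]$, add, and use \eqref{press} and \eqref{lip}. The
result is
\[
\Delta_{3R}(g)\le C_0g+\frac{C_1}{gR}\big(K_R\Delta_R(2g)+R^{-2}+g^2\big),
\]
where we may take $C_1\ge1$. Put $g_R=18C_1K_R/R$ and choose $g=g_{3R}$. For large $R$ we have
$2g_{3R}\le g_R\le3g_{3R}$, $C_1K_R/(g_{3R}R)\le1/6$ and $R^{-2}+g_{3R}^2\le g_{3R}$. Therefore
\[
\frac{\Delta_{3R}(g_{3R})}{g_{3R}}\le C_0+1+\frac12\,\frac{\Delta_R(g_R)}{g_R}.
\]
So $\Delta_r(g_r)/g_r$ is bounded along $r=3^k$. For large $k$ this gives
$\Delta_r(g_r)\le\sqrt{\log r}/r$. Finally, $\limsup_{\ep\to0}\delta_r(h)\le\Delta_r(g_r)$ whenever
$|h-h_0|\le g_r$.
\end{proof}

\subsection{Improving the bound}

A collar of radius $r$ has about $8r$ squares, so an influence of order $1/r$ is the borderline
case. We gain a logarithm by attempting to couple the two extreme measures at each of $r$
successive collars.

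\begin{lemma}\label{lemimp}
There is $r_0$, depending only on $P$ and $I$, such that if \eqref{start} holds for some $r\ge r_0$
then $\delta_{3r}(h)\le3^{-4}\delta_r(h)$ for all small $\ep$.
\end{lemma}

\begin{proof}
Take $\ep$ so small that $r\delta_r\le2\sqrt{\log r}$ and $\ep^4r\le1$. For an integer $s$ with
$r\le s\le2r$, let $\sigma$ be the restriction of $\mu_{3r}^+-\mu^-_{3r}$ to the sites with $|x|=s$.
Write $\sigma=\sigma_+-\sigma_-$ for its Jordan decomposition, and $t_s$ for the common mass of
$\sigma_\pm$. By the Markov property, $t_s$ is also the total variation distance between
$\mu^\pm_{3r}$ on $\bar\L_s$. In particular $t_s$ increases with $s$.

By (L1), $\sigma(f)\ge0$ for increasing $f$. Strassen's theorem \cite{St65} gives a measure $\varpi$
of mass $t_s$ on pairs $\xi\le\xi'$, with marginals $\sigma_-$ and $\sigma_+$. On $\bar\L_s$,
\[
\mu_{3r}^+-\mu_{3r}^-=\int(\mu_s^{\xi'}-\mu_s^\xi)\,d\varpi .
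\]
Let $s>r$. Given $(\xi,\xi')$, let $(\phi,\phi')$ be the triangular coupling of $\mu_s^\xi$ and
$\mu_s^{\xi'}$, and let $\mathcal K$ be the left side of \eqref{KL} for the cutoff of level $0$,
center $0$ and radius $s$. After integration against $\varpi$, the law of $\phi$ on $\bar\L_s$ is
dominated by $\mu^-_{3r}$, because $\sigma_-$ is. Also $D\ge0$, and for each square $Q$ of the
collar
\[
\int\Big(\E\int_QD\Big)d\varpi=(\mu^+_{3r}-\mu_{3r}^-)(\phi(Q))\le\delta_r .
\]
So \eqref{KL}, \eqref{semi} and \eqref{KR} give
\[
\int\mathcal K\,d\varpi\le Cr(K_r\delta_r+r^{-2}+\ep^4)\le B:=C(\log r)^{3/4}.
\]
Two probability measures with relative entropy $\mathcal K$ are within
$(1-e^{-\mathcal K})^{1/2}$ in total variation \cite{BH79}. This is a concave function of
$\mathcal K$. By Jensen's inequality,
\[
t_{s-1}\le t_s\big(1-e^{-B/t_s}\big)^{1/2}\le t_s\exp\big(-\tfrac12e^{-B/t_s}\big).
\]
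If $t_r>2B/\log r$ then $e^{-B/t_s}\ge r^{-1/2}$ for all $s\ge r$, and the $r$ steps from $2r$ down
to $r$ give $t_r\le e^{-\sqrt r/2}$. In either case
\[
t_r\le C(\log r)^{-1/4}+e^{-\sqrt r/2},
\]
which is at most $3^{-4}$ for large $r$. The function $\xi\mapsto\mu_r^\xi(\phi(Q_0))$ has
oscillation $\delta_r$. Hence $\delta_{3r}\le t_r\delta_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdecay}]
Take $I=[h_0-1,h_0+1]$. Lemma \ref{lemfirst} provides $r\ge r_0$ and a neighborhood of $h_0$ on
which \eqref{start} holds. By Lemma \ref{lemimp}, \eqref{start} then holds with $3r$ in place of
$r$. By induction, $\limsup_{\ep\to0}\delta_{3^kr}\le3^{-4k}$ for all $k\ge0$. Now \eqref{decay}
follows, because $\delta_y$ decreases in $y$ and $\delta_6\le C$ by Theorem \ref{thmloc}.
\end{proof}

\section{Mixing in the presence of a pinned line}\label{secpin}

\begin{proof}[Proof of Theorem \ref{thmpin}]
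Let $w=\lceil\sqrt R\,\rceil$. Take $\ep$ so small that $\ep^4R\le1$ and
$\delta_y\le(C_*+1)y^{-4}$ for $6\le y\le w$. By Lemma \ref{lemann} there is a constant $\Gamma_0$,
depending only on $P$, $I$ and $C_*$, such that
\[
\Gamma(r,r+2w+1)\le\Gamma_0\qquad\text{whenever } r+2w+1\le R .
\]
Keep the spins on $\Sigma$ fixed. Consider the Markov kernel that takes the spins on
$\{|x|=r+2w+1\}$ to the conditional law of the spins in $\bar\L_r$. By \eqref{ratio} it contracts
total variation distance by the factor $1-e^{-\Gamma_0}$. At least $\lfloor R/(4w+2)\rfloor$ such
annuli can be nested between $\bar\L_s$ and the boundary of $\L_R$. Composing their kernels proves
item a.

For item b, let $f(a|\omega)$ be the density of the spins in $\bar\L_1\setminus\Sigma$, given the
spins $\omega$ on $\{|x|=6\}$. Let $f^\xi(a)$ and $f^{\xi'}(a)$ be its averages under the two
measures. By item a with $s=6$, and then by \eqref{ratio} and \eqref{harnack},
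\[
f^\xi(a)-f^{\xi'}(a)\le\eta(R)\sup_\omega f(a|\omega)\le\eta(R)\,e^{\Gamma(1,6)}f^{\xi'}(a).
\]
This is item b, after an increase of the constant in $\eta$.
\end{proof}

\section{Hypercontractivity}\label{sechyp}

\subsection{The entropy inequality}

We begin with a single pair of variables. Subscripts denote marginals.

\begin{lemma}\label{lemtwo}
Suppose that the law $\mu$ of $(X,Y)$ has a density $w$ with respect to $\mu_X\otimes\mu_Y$, and
that $|w-1|\le\eta$. Then for every probability measure $\omega$,
\[
\KL(\omega_X|\mu_X)+\KL(\omega_Y|\mu_Y)\le(1+2\eta)\KL(\omega|\mu).
\]
\end{lemma}

\begin{proof}
We may assume that the right side is finite. Let $f$ and $f'$ be the densities of $\omega_X$ and
$\omega_Y$ with respect to $\mu_X$ and $\mu_Y$. The left side equals $\omega(\log f(X)f'(Y))$. By
Jensen's inequality this is at most $\KL(\omega|\mu)+\log\mu(f(X)f'(Y))$. Now
\[
\mu(f(X)f'(Y))-1=\iint(w-1)(f-1)(f'-1)\,d\mu_Xd\mu_Y\le\eta\|f-1\|_1\|f'-1\|_1 .
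\]
By Pinsker's inequality, each of the last two norms is at most $(2\KL(\omega|\mu))^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcrit}]
It suffices to treat positive $F$ and $G$ that are bounded and bounded away from zero. Let $\omega$
be the probability measure proportional to $FG\mu$. Let $K(i,j)$ be the relative entropy of $\omega$
with respect to $\mu$, when both are restricted to $X_1,\dots,X_i,Y_1,\dots,Y_j$. This is increasing
in $i$ and in $j$, and $K(0,0)=0$. Put $a_k=K(k,k)-K(k-1,k-1)$, so that $\sum_ka_k=\KL(\omega|\mu)$.

Apply Lemma \ref{lemtwo} to the conditional laws of $(X_i,Y_j)$ given the earlier variables of both
sequences, and average with respect to $\omega$. By the chain rule for relative entropy,
\begin{align*}
K(i,j-1)+K(i-1,j)&-K(i,j)-K(i-1,j-1)\\
&\le2\eta_{|i-j|}\big(K(i,j)-K(i-1,j-1)\big)\\
&\le2\eta_{|i-j|}\sum_{k=\min(i,j)}^{\max(i,j)}a_k .
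\end{align*}
Sum over $1\le i,j\le L$. The left side telescopes to $K(L,0)+K(0,L)-K(L,L)$. On the right, a given
$a_k$ occurs for at most $2(d+1)$ pairs with $|i-j|=d$. Therefore
\[
\KL(\omega_X|\mu_X)+\KL(\omega_Y|\mu_Y)\le p\,\KL(\omega|\mu).
\]
It follows that
\begin{align*}
\log\mu(FG)&=\omega(\log F)+\omega(\log G)-\KL(\omega|\mu)\\
&\le\tfrac1p\big(\omega(\log F^p)-\KL(\omega_X|\mu_X)\big)
+\tfrac1p\big(\omega(\log G^p)-\KL(\omega_Y|\mu_Y)\big).
\end{align*}
By Jensen's inequality the last line is at most $\log\|F\|_p+\log\|G\|_p$.
\end{proof}

\subsection{Proof of the main theorem}

We use three standard facts about a symmetric Markov semigroup $e^{-t\hat H}$ on a probability
space \cite{G75}, \cite[Sections 5.1 and 5.2]{BGL}.
\begin{itemize}
\item[(S1)] If $\|e^{-T\hat H}\|_{2\to4}\le1$ then $\Ent(u^2)\le4T(\hat Hu,u)$.
\item[(S2)] If $\Ent(u^2)\le2c(\hat Hu,u)$ then $|(F,e^{-t\hat H}G)|\le\|F\|_p\|G\|_q$ whenever
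$p,q>1$ and $(p-1)(q-1)\ge e^{-2t/c}$.
\item[(S3)] Under the same hypothesis $\hat H\ge1/c$ on the functions of mean zero.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thmM}]
\emph{Condition 1 implies Condition 2.} Suppose that Condition 1 holds at $h_0$, and let $h$ lie in
the neighborhood given by Theorem \ref{thmdecay}. Let $T\ge12$ be an integer, to be chosen below.
Let $\ell=2L>2T$, and let $\mu$ be the lattice measure on the torus with sides $\ell$ and
$\ell'\ge\ell$. Take $\ep$ so small that Theorem \ref{thmpin} applies for all $12\le R<L$.

For $1\le i\le L$, let $X_i$ consist of the spins on the row $x_2=0$ with $i-1\le|x_1|<i$, the
site $x_1=L$ being included in $X_L$. Define $Y_i$ in the same way on the row $x_2=T$.

Let $i\le j$ and put $R=\max(T,j-i)<L$. The sites of $Y_j$ form two intervals. They lie in the
translates of $\bar\L_1$ centered at $(j,T)$ and at $(-j,T)$. The translates of $\L_R$ with these
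centers contain no site of $X_1,\dots,X_i$. Condition on $X_1,\dots,X_i$ and on
$Y_1,\dots,Y_{j-1}$, and reveal the two intervals one after the other. At each step, the spins
already known in the relevant box lie on its horizontal axis. So the conditional law of the
interval is an average, over boundary conditions, of the laws in Theorem \ref{thmpin}. By item b
of that theorem, a change in the value of $X_i$ changes the conditional density of $Y_j$ by a
factor of at most $(1+\eta(R))^2$. The case $i\ge j$ is symmetric. The hypothesis of Theorem
\ref{thmcrit} therefore holds with
\[
\eta_k=\big(1+\eta(\max(T,k))\big)^2-1 .
\]
The sum $\sum_k(k+1)\eta_k$ tends to zero as $T\to\infty$. Fix $T$ so that the exponent in Theorem
\ref{thmcrit} is at most $4/3$. This choice depends only on $P$, $I$ and $C_*$. We obtain
\[
|\mu(F(X)G(Y))|\le\|F\|_{4/3}\|G\|_{4/3}.
\]
Take $F$ and $G$ to be bounded continuous functions of finitely many smeared fields on the two
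rows. Let $\ep\to0$ and then $\ell'\to\infty$. By (L3),
\[
|(F,e^{-T\hat H_\ell}G)|\le\|F\|_{L^{4/3}(m_\ell)}\|G\|_{L^{4/3}(m_\ell)} .
\]
Such functions are dense. So $e^{-T\hat H_\ell}$ is a contraction from $L^{4/3}$ to $L^4$, and hence
from $L^2$ to $L^4$. By (S1), \eqref{I1} holds with $c=2T$ for all $\ell>2T$ and all $h$ in the
neighborhood of $h_0$.

\medskip
\emph{Condition 2 implies Condition 1.} Let $\Phi=\int_0^\ell\phi(x)\,dx$, so that
$H_\ell(h+g)=H_\ell(h)-g\Phi$. By \eqref{I1} and \eqref{form},
\[
\Ent_{m_\ell}(f(\Phi)^2)\le c\,\ell\,m_\ell(f'(\Phi)^2).
\]
Herbst's argument \cite[Section 5.4]{BGL} gives
$\log m_\ell(e^{t\Phi})\le t\,m_\ell(\Phi)+c\ell t^2/4$ for all real $t$. Federbush's theorem
\cite{Fe69,G75} states that \eqref{I1} implies $\hat H_\ell-W\ge-(2c)^{-1}\log m_\ell(e^{2cW})$ for
a potential $W$. With $W=g\Phi$ we find
\[
\lambda_\ell(h+g)\ge\lambda_\ell(h)-g\,m_\ell(\Phi)-c^2\ell g^2/2 .
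\]
Add the same inequality for $-g$, divide by $\ell$, and let $\ell\to\infty$. This gives
\begin{equation}\label{chi}
\P(h+g)+\P(h-g)-2\P(h)\le c^2g^2 .
\end{equation}

\medskip
\emph{Item a.} We have shown that Condition 1 at $h_0$ implies Condition 2 on a neighborhood of
$h_0$, with constants uniform on that neighborhood. So $\mathcal R$ is open, and the constants are
uniform on its compact subsets. A convex function has a second order Taylor expansion at almost
every point, and Condition 1 holds at such points.

\medskip
\emph{Item b.} Fix $s$ and $R\ge\max(12,2s)$. Consider any two measures among the $\nu_\ell$ with
$\ell>2R$ and the $\nu_\zeta$ with $\zeta=1$ on $[-R,R]^2$. Their lattice approximations are Gibbs
in $\L_R$. By item a of Theorem \ref{thmpin}, with $\Sigma$ empty, and by (L3), the two measures
differ by at most $\eta(R)$ in total variation on the fields in $(-s,s)^2$. This proves convergence
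to a common limit $\nu$. The bound of Theorem \ref{thmloc} passes to the limit and to all
translates, so $\nu$ is carried by tempered distributions. The family $\{\nu_\zeta\}$ is mapped to
itself by Euclidean motions, so $\nu$ is Euclidean invariant. Reflection positivity is inherited
from $\nu_\ell$.

\medskip
\emph{Items c, d and e.} Let $F$ and $G$ be as in item c, and suppose first that they are bounded
and depend on the field in a bounded region. Let $F_0$ and $G_0$ be their conditional expectations
under $\nu_\ell$ given the field at times $0$ and $t$ respectively. By the Markov property,
$\nu_\ell(FG)=(F_0,e^{-t\hat H_\ell}G_0)$. Conditional expectation contracts $L^p$ norms. So (S2)
gives item c for $\nu_\ell$, and (S3) gives
\[
|\nu_\ell(FG)-\nu_\ell(F)\nu_\ell(G)|\le e^{-t/c}\|F\|_2\|G\|_2 .
\]
Both inequalities pass to $\nu$ by item b, and then extend to general $F$ and $G$ by density. The
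first is item c. In the second, take $G$ to be the reflection of $F$, translated by $t$. It then
says that the spectral measure of the vector defined by $F-\nu(F)$ is supported in $[1/c,\infty)$.
These vectors are dense in the orthogonal complement of the vacuum, which proves item e. Item d is
the limit of \eqref{I1}, written by means of \eqref{form}, as $\ell\to\infty$.
\end{proof}

\section{Examples and remarks}

\begin{example}[The quartic interaction]
Let $P(t)=\lambda t^4+\mu t^2$ with $\lambda>0$ and $\mu\in\R$. By the Lee--Yang theorem of Simon
and Griffiths \cite{SG73}, $\P$ is real analytic for $h\ne0$. So the Hamiltonian is intrinsically
hypercontractive, uniformly in the volume, in every nonzero field. This includes arbitrarily deep
double wells. In the two phase region \cite{GJS75}, $\P$ has a corner at $h=0$. There Condition 2
fails, so the exceptional set in item a can be nonempty.
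\end{example}

\begin{example}[Weak coupling and strong fields]
Let $P$ be arbitrary. If $P$ is replaced by a small positive multiple of itself, the cluster
expansion \cite{GJS74} shows that $\P$ is smooth near $h=0$. So every weakly coupled $P(\phi)_2$
theory satisfies Nelson's inequality in infinite volume. For any $P$, the pressure is analytic when
$|h|$ is large \cite{Sp74}. The complement of $\mathcal R$ is therefore compact.
\end{example}

\begin{example}[Strong coupling without symmetry]
Let $P$ have degree six or more, with several wells of unequal depth and coefficients of any size.
In general neither an expansion nor the Lee--Yang theorem applies. By item a, an arbitrarily small
change in the linear coefficient of $P$ suffices to make the Hamiltonian intrinsically
hypercontractive in infinite volume.
\end{example}

\begin{remark}[What is not proved]
For the free field of mass $m$ one has $c=1/m$ and $\P''=1/m^2$, so that \eqref{chi} is an equality.
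For interacting fields our upper bound on $c$ is crude, and we do not know whether the best constant
is the inverse of the physical mass. We have shown that the exceptional set is closed and null, but
not that it is finite. The proof is confined to two space-time dimensions. It uses the logarithmic
growth of $v_k$ in Section \ref{secsemi}, the length of a collar in Lemma \ref{lemimp}, and the fact
that a line crosses a collar in a bounded number of squares in Lemma \ref{lemann}.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{ABBD} O. Abdelghani, R. Bauerschmidt, T. Bodineau and B. Dagallier, \emph{Log-Sobolev
inequality for the sinh-Gordon model}, arXiv:2609.28091.

\bibitem{AP19} M. Aizenman and R. Peled, \emph{A power-law upper bound on the correlations in the 2D
random field Ising model}, Comm. Math. Phys. 372 (2019), 865--892.

\bibitem{AH77} S. Albeverio and R. H{\o}egh-Krohn, \emph{Dirichlet forms and diffusion processes on
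rigged Hilbert spaces}, Z. Wahrsch. Verw. Gebiete 40 (1977), 1--57.

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion
operators}, Springer, 2014.

\bibitem{BD24} R. Bauerschmidt and B. Dagallier, \emph{Log-Sobolev inequality for the $\varphi^4_2$
and $\varphi^4_3$ measures}, Comm. Pure Appl. Math. 77 (2024), 2579--2612.

\bibitem{BH79} J. Bretagnolle and C. Huber, \emph{Estimation des densit\'es: risque minimax},
Z. Wahrsch. Verw. Gebiete 47 (1979), 119--137.

\bibitem{CC09} E. Carlen and D. Cordero-Erausquin, \emph{Subadditivity of the entropy and its
relation to Brascamp--Lieb type inequalities}, Geom. Funct. Anal. 19 (2009), 373--405.

\bibitem{Ce01} F. Cesi, \emph{Quasi-factorization of the entropy and logarithmic Sobolev
inequalities for Gibbs random fields}, Probab. Theory Related Fields 120 (2001), 569--584.

\bibitem{DPP02} P. Dai Pra, A. M. Paganoni and G. Posta, \emph{Entropy inequalities for unbounded
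spin systems}, Ann. Probab. 30 (2002), 1959--1976.

\bibitem{DS84} E. B. Davies and B. Simon, \emph{Ultracontractivity and the heat kernel for
Schr\"odinger operators and Dirichlet Laplacians}, J. Funct. Anal. 59 (1984), 335--395.

\bibitem{DSS23} J. Ding, J. Song and R. Sun, \emph{A new correlation inequality for Ising models
with external fields}, Probab. Theory Related Fields 186 (2023), 477--492.

\bibitem{Fe69} P. Federbush, \emph{Partially alternate derivation of a result of Nelson},
J. Math. Phys. 10 (1969), 50--52.

\bibitem{FS77} J. Fr\"ohlich and B. Simon, \emph{Pure states for general $P(\phi)_2$ theories:
construction, regularity and variational equality}, Ann. of Math. 105 (1977), 493--526.

\bibitem{GJS74} J. Glimm, A. Jaffe and T. Spencer, \emph{The Wightman axioms and particle structure
in the $P(\phi)_2$ quantum field model}, Ann. of Math. 100 (1974), 585--632.

\bibitem{GJS75} J. Glimm, A. Jaffe and T. Spencer, \emph{Phase transitions for $\phi^4_2$ quantum
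fields}, Comm. Math. Phys. 45 (1975), 203--216.

\bibitem{G75} L. Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. 97 (1975),
1061--1083.

\bibitem{G24} L. Gross, \emph{Invariance of intrinsic hypercontractivity under perturbation of
Schr\"odinger operators}, arXiv preprint, December 2024.

\bibitem{GRS75} F. Guerra, L. Rosen and B. Simon, \emph{The $P(\phi)_2$ Euclidean quantum field
theory as classical statistical mechanics}, Ann. of Math. 101 (1975), 111--259.

\bibitem{GRS75b} F. Guerra, L. Rosen and B. Simon, \emph{Correlation inequalities and the mass gap
in $P(\phi)_2$. III}, Comm. Math. Phys. 41 (1975), 19--32.

\bibitem{GRS76} F. Guerra, L. Rosen and B. Simon, \emph{Boundary conditions for the $P(\phi)_2$
Euclidean field theory}, Ann. Inst. H. Poincar\'e A 25 (1976), 231--334.

\bibitem{HK74} R. H{\o}egh-Krohn, \emph{Relativistic quantum statistical mechanics in
two-dimensional space-time}, Comm. Math. Phys. 38 (1974), 195--224.

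\bibitem{Im81} J. Imbrie, \emph{Phase diagrams and cluster expansions for low temperature
$P(\phi)_2$ models. I, II}, Comm. Math. Phys. 82 (1981), 261--343.

\bibitem{Kn57} H. Knothe, \emph{Contributions to the theory of convex bodies}, Michigan Math. J. 4
(1957), 39--52.

\bibitem{LM72} J. L. Lebowitz and A. Martin-L\"of, \emph{On the uniqueness of the equilibrium state
for Ising spin systems}, Comm. Math. Phys. 25 (1972), 276--282.

\bibitem{LY93} S. L. Lu and H.-T. Yau, \emph{Spectral gap and logarithmic Sobolev inequality for
Kawasaki and Glauber dynamics}, Comm. Math. Phys. 156 (1993), 399--433.

\bibitem{MO94} F. Martinelli and E. Olivieri, \emph{Approach to equilibrium of Glauber dynamics in
the one phase region. I, II}, Comm. Math. Phys. 161 (1994), 447--514.

\bibitem{MOS94} F. Martinelli, E. Olivieri and R. H. Schonmann, \emph{For 2-D lattice spin systems
weak mixing implies strong mixing}, Comm. Math. Phys. 165 (1994), 33--47.

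\bibitem{MW17} J.-C. Mourrat and H. Weber, \emph{The dynamic $\Phi^4_3$ model comes down from
infinity}, Comm. Math. Phys. 356 (2017), 673--753.

\bibitem{Ne73} E. Nelson, \emph{The free Markoff field}, J. Funct. Anal. 12 (1973), 211--227.

\bibitem{Ott25} S. Ott, \emph{A new perspective on the equivalence between weak and strong spatial
mixing in two dimensions}, arXiv:2502.04117.

\bibitem{Pr74} C. J. Preston, \emph{A generalization of the FKG inequalities}, Comm. Math. Phys. 36
(1974), 233--241.

\bibitem{Si74} B. Simon, \emph{The $P(\phi)_2$ Euclidean (quantum) field theory}, Princeton
University Press, 1974.

\bibitem{SG73} B. Simon and R. B. Griffiths, \emph{The $(\phi^4)_2$ field theory as a classical
Ising model}, Comm. Math. Phys. 33 (1973), 145--164.

\bibitem{Sp74} T. Spencer, \emph{The mass gap for the $P(\phi)_2$ quantum field model with a strong
external field}, Comm. Math. Phys. 39 (1974), 63--76.

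\bibitem{St65} V. Strassen, \emph{The existence of probability measures with given marginals},
Ann. Math. Statist. 36 (1965), 423--439.

\bibitem{SZ92} D. W. Stroock and B. Zegarlinski, \emph{The equivalence of the logarithmic Sobolev
inequality and the Dobrushin--Shlosman mixing condition}, Comm. Math. Phys. 144 (1992), 303--323.

\end{thebibliography}

\end{document}
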